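\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{proposition*}{Proposition}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\up}{{}^{*}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}

\begin{document}
\title[Dual complex and inner metric]{The dual complex is a metric
invariant of a singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Construction}
A resolution of a singular point produces a finite cell complex, which
records how the components of the fibre over this point meet.
Throughout, $X\subset\C^N$ is a reduced algebraic set of pure dimension
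$n\ge1$ passing through the origin $o$. The singularity $(X,o)$ need
not be normal or isolated. By \cite{Artin}, every isolated analytic
singularity of pure dimension is of this form. \emph{A log-resolution}
is a proper birational morphism $\pi\colon Y\to X$ such that $Y$ is
smooth and $E=\pi^{-1}(o)=\bigcup E_i$ is a simple normal crossing
(snc) divisor. Its \emph{dual complex} $\Gamma(E)$ has one $m$-simplex
for each component of each intersection
$E_{i_0}\cap\dots\cap E_{i_m}$, $i_0<\dots<i_m$, and the faces are
attached according to the inclusions of these components.

Stepanov \cite{Stepanov} proved that for an isolated singularity the
homotopy type of $\Gamma(E)$ does not depend on $\pi$. Thuillier
\cite{Thuillier} extended this to arbitrary singularities over a
perfect field. In characteristic $0$ even the simple homotopy type is
independent of $\pi$ (see \cite{ABW}, \cite{Payne},
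\cite[\S1]{dFKX}), and de Fernex, Koll\'ar and Xu \cite{dFKX} found a
distinguished representative of it in many cases. These results compare
resolutions of one and the same germ, so they make the dual complex an
\emph{analytic} invariant. We shall see that it is determined by the
metric space underlying the germ.

\emph{The inner distance} $\ell(x,y)$ is the infimum of the lengths of
paths in $X$ from $x$ to $y$; it is convenient to truncate it at $1$.
\emph{The outer distance} is $|x-y|$. A homeomorphism is
\emph{bi-$\alpha$-H\"older} if it and its inverse satisfy the H\"older
condition with exponent $\alpha$. For plane curves this equivalence was
studied in \cite{FSS}. The inner metric of normal surface singularities
is described in \cite{BNP} and \cite{BFP}; for them the homotopy type
of the resolution graph is already determined by the link
\cite{Neumann}.

\section{Simple homotopy type of the dual complex is a bi-Lipschitz
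invariant}
\begin{theorem}\label{T:main}
Suppose that for every $\alpha<1$ there is a homeomorphism of germs
$(X,o)\to(X',o')$ which is bi-$\alpha$-H\"older for the inner
distances. Then for any log-resolutions $(Y,E)\to(X,o)$ and
$(Y',E')\to(X',o')$ the complexes $\Gamma(E)$ and $\Gamma(E')$ have the
same simple homotopy type. In particular, this holds if the germs are
bi-Lipschitz homeomorphic for the inner or for the outer distances.
\end{theorem}
The homeomorphisms may depend on $\alpha$ and need not be subanalytic.
Stepanov's theorem corresponds to the identity map. The hypothesis on
the exponents is optimal: no fixed $\alpha<1$ is enough, already for
$n=3$ (Theorem~\ref{T:sharp}).

We shall use the independence of $\pi$ recalled above and the following
four results.
\begin{theorem}[{Weak toroidalization, \cite{AK},
\cite[Theorem 1.1]{ADK}}]\label{T:tor}
Let $V\to W$ be a dominant morphism of projective varieties over a
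field of characteristic $0$, and let $R\subsetneq V$ be closed. There
are smooth projective varieties with birational morphisms
$\tilde V\to V$, $Y\to W$, and snc divisors $\tilde D\subset\tilde V$,
$D\subset Y$, such that $\tilde D$ contains the preimage of $R$ and the
induced map $(\tilde V,\tilde D)\to(Y,D)$ is a toroidal morphism. In
particular, this map is surjective on logarithmic tangent spaces at
every point.
\end{theorem}
\begin{theorem}[{Finiteness principle, \cite[Theorem 1.1]{FS}}]
\label{T:FS}
Let a nonempty compact convex set $F(y)\subset\mathbb R^m$ be given for
each point $y$ of a metric space. If $F$ has a $\lambda$-Lipschitz
selection on every subset of at most $2^m$ points, then it has a
$C\lambda$-Lipschitz selection, where $C$ depends only on $m$.
\end{theorem}
\begin{theorem}[{\cite[\S3]{Thuillier}}]\label{T:Thu}
Let $D$ be an snc divisor on a smooth variety $Y$ over a trivially
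valued perfect field. Consider the points of the Berkovich space of
$Y\setminus D$ which have a centre on $Y$. They contain the cone over
$\Gamma(D)$ as the set of monomial valuations. Send each point to the
monomial valuation with the same values on the local equations of the
components of $D$. This retraction is homotopic to the identity by a
homotopy preserving its fibres.
\end{theorem}
\begin{theorem}[Chapman, Edwards, Lacher; see \cite{Chapman},
\cite{Lacher}]\label{T:CE}
Let $Q$ be the Hilbert cube. If a compact absolute neighbourhood
retract (ANR) $S$ maps with contractible fibres onto a
finite-dimensional compact metrizable space $S'$, then $S'$ is an ANR
and $S\times Q$ is homeomorphic to $S'\times Q$. Two compact polyhedra
whose products with $Q$ are homeomorphic have the same simple homotopy
type.
\end{theorem}

The plan is as follows. In Section~\ref{S:leaves} we let the
``asymptotic isometries'' of $X$ act on an infinitely small link, and
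call the components of their orbits \emph{leaves}. The space $\Sigma$
of leaves depends only on the metric, but it turns out to be a quotient
of the non-Archimedean link of $(X,o)$. In Section~\ref{S:contr} we
show that the fibres of this quotient map are contractible. In
Section~\ref{S:proof} we pass to the dual complex.

\section{The space of leaves}\label{S:leaves}
The letter $C$ stands for various real constants. The part of $X$ in
the closed unit ball is a finite union of compact semialgebraic sets on
each of which $\ell(x,y)\le C|x-y|$ (see \cite{BM}). Hence in this
ball:
\begin{itemize}
\item[(a)] a set of outer diameter $R$ is a union of at most $C$ sets
of inner diameter $\le CR$, and if it is connected, then it has inner
diameter $\le CR$;
\item[(b)] $\ell(x,o)\le C|x|$ and, by the {\L}ojasiewicz inequality,
$\ell(x,y)\le C|x-y|^\beta$ for some $\beta>0$.
\end{itemize}
Applying (a) to the image of a shortest path, we see that an outer
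$\alpha$-H\"older map of germs is inner $\alpha$-H\"older. So the last
assertion of Theorem~\ref{T:main} follows from the first.

Fix a nonprincipal ultrafilter $\omega$ on the positive integers $j$,
and write $\up S$ for the ultrapower of a set $S$. Sets and maps given
by sequences of sets and maps are called \emph{internal}. For real
$t>0$ we regard $t^j$ as an element of $\up\mathbb R$. We often use
\emph{saturation}: countably many internal conditions can be satisfied
together if any finitely many of them can. \emph{A $\Pi$-set} is a
countable intersection of internal sets. By saturation, a projection of
a $\Pi$-set is a $\Pi$-set. \emph{A path} in a subset of $\up X$ is an
internal continuous map from $\up[0,1]$ with all its values in this
subset.

For $a=(a^{(j)})$ in $\up\C$ or $\up\C^N$ put
$$\|a\|=\lim\nolimits_\omega|a^{(j)}|^{1/j},$$
and write $a\approx b$ if $\|a-b\|=0$. Then
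$K=\{a\in\up\C:\|a\|<\infty\}/{\approx}$ is Robinson's valued field
\cite{LR}. It is algebraically closed and spherically complete, its
value group is $\mathbb R_{>0}$, and its subfield $\C$ is trivially
valued. On $K^N$ the norm $\|\cdot\|$ is the maximum norm. Unless
stated otherwise, distances and diameters in $\up\C^N$ refer to
$\|\cdot\|$. By the {\L}ojasiewicz inequality, a $K$-point of norm $<1$
of an algebraic set $W\subset\C^N$ lifts to $\up W$.

Let $k\subset\C$ be a countable algebraically closed field of
definition of $X$, and let $\fm\subset k[X]$ be the ideal of $o$.
\emph{The non-Archimedean link} $\cL$ is the set of multiplicative
seminorms on $k[X]$ which are trivial on $k$ and satisfy
$\max_a|z_a|=1/2$, where $z_1,\dots,z_N$ are the coordinates. It is
compact and metrizable in the topology of pointwise convergence. Put
$$M=\{x\in\up X:\|x\|=1/2\},\qquad p\colon M\to\cL,\quad
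|f|_{p(x)}=\|f(x)\|.$$
The map $p$ is onto. Indeed, any finitely generated real valued
extension of $k$ embeds in $K$, one generator at a time, because $K$ is
algebraically closed and spherically complete, has all real values and
has an uncountable residue field. The preimage under $p$ of a closed
set is a $\Pi$-set, and by saturation the image of a $\Pi$-set is
closed. The image of a path is connected, since its projection to any
finite set of coordinates $|f|$ is a Hausdorff limit of continua.
\emph{The support} of $x\in M$ is the irreducible $k$-variety $W$
defined by all $f$ with $\|f(x)\|=0$. After replacing $x$ by a point
$\approx x$, we have $x\in\up U$ for every nonempty $k$-open set
$U\subset W$.

Put $\delta(x,y)=\|\ell(x,y)\|$. By (b), on $M$ the conditions
$\delta(x,y)=0$ and $x\approx y$ are equivalent, and such points are
joined by a path of diameter $0$. \emph{An $\eps$-isometry} from $X$ to
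$X'$ is an internal homeomorphism $g\colon V\to V'$ between subsets of
$\up X$ and $\up X'$, each containing all points of norm $<1-\eps$,
such that
$$g(o)=o',\qquad|\delta(gx,gy)-\delta(x,y)|\le\eps\quad
\text{for all }x,y\in V.$$
The numbers $\eps$ add under composition. Since $t^\alpha\to t$
uniformly on $[0,1]$ as $\alpha\to1$, the hypothesis of
Theorem~\ref{T:main} gives an $\eps$-isometry for every $\eps>0$. By
saturation, \emph{there is a $0$-isometry from $X$ to $X'$}. This, and
the equality $\dim X=\dim X'$, is all that we shall use.

Let $G$ be the set of $0$-isometries from $X$ to itself. They induce a
group of bijections of $M$. \emph{The orbit} of $x\in M$ consists of
all $y\approx gx$, $g\in G$. \emph{A leaf} is a path component of an
orbit. Let $\Sigma$ be the set of leaves.

The next lemma supplies elements of $G$. It is a quantitative form of
Mostowski's Lipschitz isotopy theorem \cite{Mostowski}. Given an snc
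divisor $D$ on a smooth projective variety $Y$, we fix a Hermitian
metric $|\cdot|_{\log}$ on $T_Y(-\log D)$ and denote by $\ell_{\log}$
the resulting distance on $Y\setminus D$.

\begin{lemma}\label{L:flow}
Let $W\subset\C^N$ be an irreducible $k$-variety, and let
$P\subset k[z_1,\dots,z_N]$ be a finite set containing the coordinates.
There are a smooth projective $k$-variety $Y$, an snc divisor $D$ such
that $U=Y\setminus D$ is an open subset of $W$, and a constant $C$ with
the following properties.

{\rm(i)} Every vector $\xi\in T_xU$ with $|\xi|_{\log}\le1$ extends to
a vector field $v$ on $\C^N$ such that $\Lip v\le C$ and
$|df(v)|\le C|f|$ for $f\in P$.

{\rm(ii)} For $x,y\in U$ there is a homeomorphism of $\C^N$ taking $x$
to $y$ which changes Euclidean distances and the functions $|f|$,
$f\in P$, at most by the factor $\exp(C\ell_{\log}(x,y))$. Along some
path from $x$ to $y$ in $U$ these functions vary at most by the same
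factor.
\end{lemma}
\begin{proof}
Let $l=2^{2N}$, let $\overline W$ be the projective closure of $W$, and
write $(y_0,\dots,y_l)$ for a point of
$V=\overline W\times(\mathbb P^N)^l$. Consider the functions $f(y_i)$,
where $0\ne f\in P$ and $i\ge1$, and all coordinates of the differences
$y_i-y_{i'}$, $0\le i<i'\le l$. Let $R$ be the union of their zero sets
and the divisor at infinity. Apply Theorem~\ref{T:tor} to
$V\to\overline W$. For each of our functions $u$, the form $du/u$ is a
regular logarithmic form on $\tilde V$, hence bounded. By compactness,
a logarithmic vector of norm $\le1$ at $x\in Y$ lifts, at any point of
$\tilde V$ over $x$, to a logarithmic vector of norm $\le C$.

Suppose that $x$ lies over $y_0\in W$, and let $v_0\in\C^N$ be the
image of such a vector. The map $\tilde V\to Y\times(\mathbb P^N)^l$ is
onto. So for all $y_1,\dots,y_l$ with $(y_0,\dots,y_l)\notin R$ we
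obtain vectors $v_1,\dots,v_l\in\C^N$ such that
$$|v_i-v_{i'}|\le C|y_i-y_{i'}|\quad(i,i'\ge0),\qquad
|df_{y_i}(v_i)|\le C|f(y_i)|\quad(i\ge1).$$
These tuples are dense in $(\C^N)^l$, and $|v_i|\le C|y_i|$ for
$i\ge1$. Passing to the limit, we get such vectors for all tuples. Now
apply Theorem~\ref{T:FS} on $\C^N$ with $F(y_0)=\{v_0\}$ and
$$F(y)=\{v:|df_y(v)|\le C|f(y)|\text{ for }f\in P\},\qquad y\ne y_0.$$
The selection is a field as in (i); at $y_0$ the inequalities hold by
continuity. This property survives if we pass to a higher model whose
boundary contains the preimage of $D$, since the differential of such a
morphism is bounded in the logarithmic metrics. So we may assume that
$U$ is open in $W$.

For (ii), take a shortest geodesic from $x$ to $y$ with unit speed. The
fields satisfying the inequalities of (i) form a compact metrizable set
under locally uniform convergence. Hence we can extend the velocity
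vectors to such fields measurably in time. Integrate this
time-dependent field and use Gronwall's inequality.
\end{proof}

Let $D_i$ be the components of $D$, and let $\theta_i$ be a Hermitian
norm of the canonical section of $\mathcal O(D_i)$. Cover $Y$ by
finitely many small coordinate polydiscs adapted to $D$. If $x,y\in U$
lie in one of them, then
\begin{equation}\label{E:chart}
\ell_{\log}(x,y)\le C\Bigl(1+\sum_i|\log\theta_i(x)-\log\theta_i(y)|
\Bigr).
\end{equation}
Up to a bounded factor, $\theta_i$ is the maximum of the normalized
absolute values of homogeneous equations of $D_i$ over $k$. So for
$x\in M\cap\up U$ with support $W$, the number $\|\theta_i(x)\|$ is a
positive continuous function of the valuation $p(x)$ of $k(W)$.

\begin{lemma}\label{L:fibre}
If $p(x)=p(y)$, then $x$ and $y$ are joined by a path in this fibre of
$p$, and there is $g\in G$ with $gx\approx y$ and $p\circ g=p$.
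\end{lemma}
\begin{proof}
Let $W$ be the common support; we may assume that $x,y\in\up W$. Apply
Lemma~\ref{L:flow} to a set $P$ containing equations of $X$. Let $D_i$,
$i\in I$, be the components containing the centre of $p(x)$ on $Y$, and
let $S$ be the component of their intersection containing it. The
$\omega$-limits of $x$ and $y$ in $Y(\C)$ lie in the closure of the
centre, hence in $S$. We have $\|\theta_i(x)\|=\|\theta_i(y)\|$, and
this number is $<1$ exactly for $i\in I$.

Join the two limits by a chain of polydiscs such that consecutive ones
share a point of $S$ lying on no $D_i$ with $i\notin I$. Infinitely
near to each such point choose a point of $\up U$ with the same values
$\|\theta_i\|$. Then \eqref{E:chart} shows that $\ell_{\log}(x,y)/j$ is
infinitesimal. Thus Lemma~\ref{L:flow}\,(ii) gives a $0$-isometry
taking $x$ to $y$ and preserving $\|f\|$ for $f\in P$, and a path from
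$x$ to $y$ on which these $\|f\|$ are constant. Let $P$ grow and use
saturation.
\end{proof}

\begin{lemma}\label{L:Sigma}
Every leaf is the preimage of a compact connected subset of $\cL$. With
the quotient topology of the resulting map $q\colon\cL\to\Sigma$, the
space $\Sigma$ is compact and metrizable. A $0$-isometry from $X$ to
$X'$ induces a homeomorphism $\Sigma\to\Sigma'$.
\end{lemma}
\begin{proof}
By Lemma~\ref{L:fibre}, orbits and leaves are unions of fibres of $p$.
The statement ``$g\in G$ and $gx\approx y$'' is a countable conjunction
of internal conditions. Hence the pairs $(x,y)$ lying in one orbit form
a $\Pi$-set. Quantifying over paths, we get the same for leaves. So
both relations descend to closed equivalence relations on $\cL$, and
$\Sigma$ is compact and metrizable. The image of a leaf is closed, and
it is connected because images of paths are.

A subset of $\Sigma$ is closed if and only if its preimage in $M$ is a
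$\Pi$-set. A $0$-isometry maps $M$ onto $M'$ and respects orbits, paths
and $\Pi$-sets. This gives the last assertion.
\end{proof}

Conversely, \emph{if $A\subset\cL$ is compact and connected, then
$Z=p^{-1}(A)$ is path connected}. Indeed, write $Z$ as a decreasing
intersection of internal sets $Z_m$, and let $T_m$ be the internal path
component in $Z_m$ of a point $x\in Z$. The closed sets $p(Z\cap T_m)$
and $p(Z\setminus T_m)$ are disjoint by Lemma~\ref{L:fibre}. So
$Z\subset T_m$ for all $m$, and saturation gives the required paths.
Thus the leaves in an orbit $O$ correspond exactly to the connected
components of $p(O)$.

\section{The fibres over the space of leaves are contractible}
\label{S:contr}
\begin{proposition*}
For every leaf $Z$ the space $p(Z)$ is contractible.
\end{proposition*}
As in Berkovich's contraction of a disc \cite{Berkovich}, we shall move
a point to the generic points of larger and larger balls around it. The
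balls will be taken inside $Z$, and the homogeneity of $Z$ will force
each of them to have only one generic point. We need three lemmas.

For $x\in K^N$ with $\|x\|<1$ and for $d\ge1$ define \emph{the $d$-th
radius}
$$\rho_d(x)=\inf\{\dist(x,W(K)):W\subset\mathbb A^N\text{ a
$k$-variety},\ \dim W<d\}.$$
The radii play the role of the inner rates of \cite{BNP}, \cite{BFP}.
They do not increase with $d$, and on $M$ we have $\rho_1=1/2$ and
$\rho_{n+1}=0$. Clearly,
\begin{equation}\label{E:lip}
\max(\rho_d(x),r)=\max(\rho_d(y),r)\qquad\text{if }\|x-y\|\le r.
\end{equation}
Let $F_i\subset K$ be the algebraic closure of $k(x_1,\dots,x_i)$. An
ordering of the coordinates is \emph{adapted to $x$} if for each $i$
the coordinate $x_i$ is one of the farthest from $F_{i-1}$. Such an
ordering can be chosen step by step. A $k$-derivation $\partial$ from a
subfield of $K$ to $K$ is \emph{bounded} if $\|\partial a\|\le\|a\|$
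for all $a$ (this is dual to Temkin's K\"ahler seminorm \cite{Temkin}).

\begin{lemma}\label{L:radii}
Take an ordering adapted to $x$.

{\rm(i)} $\rho_d(x)=\dist(x_d,F_{d-1})$ for $d\le N$.

{\rm(ii)} If $\lambda\in K$ and $\|\lambda\|=\rho_d(x)>0$, then there
are bounded derivations $\partial_1,\dots,\partial_d$ of $k(x)$ such
that $\|\partial_ix\|=\|\lambda\|$ and $(\partial_ix_a)_{i,a\le d}$ is
$\lambda$ times the identity matrix.

{\rm(iii)} The value group of $k(x)$ lies in the divisible group
generated by the nonzero radii of $x$.

{\rm(iv)} $\rho_d(x)=\max_I\rho_d(x_I)$, where $I$ runs over the sets
of $d$ coordinates. On $M$, the radius $\rho_d(x)$ is an upper
semicontinuous function of $p(x)$.
\end{lemma}
\begin{proof}
First we extend bounded derivations. Such a derivation passes to the
completion by continuity. In residue characteristic $0$, a finite
extension of a complete field is a tower of steps of two kinds. In one
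we adjoin a unit $u$ whose minimal polynomial has irreducible separable
reduction. In the other we adjoin a radical $u$, of degree equal to the
ramification index. In both cases $\|\partial u\|\le\|u\|$ and the
powers of $u$ give an orthogonal basis, so $\partial$ remains bounded.
Next, let $F$ be algebraically closed and $u\notin F$. The closed balls
with centres $\partial a$ and radii $\|u-a\|$, $a\in F$, meet pairwise,
so they have a common point in $K$. Take any such point for
$\partial u$. Since polynomials over $F$ split into linear factors,
$\partial$ is bounded on $F(u)$.

Put $r_i=\dist(x_i,F_{i-1})$. Then $r_1\ge r_2\ge\cdots$ and
$\rho_d(x)\le r_d$. Suppose that $r_d>0$. For $i\le d$ the above
construction gives a bounded $\partial_i$ vanishing on $F_{i-1}$ with
$\|\partial_ix_i\|=r_i$. Then
$\|\partial_ix_a\|\le\dist(x_a,F_{i-1})\le r_i$ for all $a$. After
rescaling and a triangular change, both with coefficients of norm
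$\le1$, we get derivations as in (ii) with $\|\lambda\|=r_d$. Let $w$
be a $K$-point of a $k$-variety of dimension $<d$, and extend the
$\partial_i$ to $k(x,w)$. Some combination $\partial=\sum c_i\partial_i$
with $\max\|c_i\|=1$ vanishes on $k(w)$. Hence
$r_d\le\|\partial(x-w)\|\le\|x-w\|$. This proves (i) and (ii).

If $a\in F_{i-1}$, then $\|x_i-a\|$ either equals $r_i$ or lies in
$\|F_{i-1}\|$. This gives (iii) by induction. In (iv) the inequality
$\ge$ is clear, and by (i) equality holds for $I=\{1,\dots,d\}$.
Finally, $\rho_d(x_I)$ is the infimum of the distances from $x_I$ to
$k$-hypersurfaces. The Newton polygon of $f$ on a general line through
a point $y$ gives
\begin{equation}\label{E:dist}
\dist(y,\{f=0\})=\min_{\kappa\ne0}
\bigl(\|f(y)\|/\|f^{(\kappa)}(y)\|\bigr)^{1/|\kappa|},
\end{equation}
where $f^{(\kappa)}$ are the partial derivatives and terms with zero
denominator are omitted. So the condition $\rho_d<r$ is open on $\cL$.
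\end{proof}

The next statement is in the spirit of the t-stratifications of
\cite{Halupczok} (see also \cite{HY}). Here $\pr$ is the projection to
the first $d$ coordinates of an ordering adapted to $x$.

\begin{lemma}\label{L:product}
Let $x\in M$ and $\rho=\rho_d(x)>0$. There is an internal continuous
family $\Phi_\tau$, $\tau\in\up\C^d$, of homeomorphisms of $\up X$ with
$\Phi_0=\mathrm{id}$ and $\Phi_{-\tau}=\Phi_\tau^{-1}$, such that for
$\|\tau\|<\rho$ the map $\Phi_\tau$ lies in $G$ and preserves every
leaf. If $\|\tau\|$, $\|\tau'\|$ and $\|z-x\|$ are less than $\rho$,
then
\begin{gather}
|\pr\Phi_\tau z-\pr\Phi_{\tau'}z-(\tau-\tau')|\le\tfrac12|\tau-\tau'|,
\label{E:contr}\\
\delta(\Phi_\tau z,\Phi_{\tau'}z)=\|\Phi_\tau z-\Phi_{\tau'}z\|
=\|\tau-\tau'\|.\label{E:isom}
\end{gather}
\end{lemma}
\begin{proof}
We may assume that $x\in\up W$, where $W$ is the support of $x$. Take
$\partial_i$ and $\lambda$ from Lemma~\ref{L:radii}, and take $(Y,D)$
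from Lemma~\ref{L:flow} for some $P$. Near the $\omega$-limit of $x$,
the sheaf $\Omega^1_Y(\log D)$ has a basis of forms $du/u$ with
$u\in k(W)$. Since $\|\partial_iu/u\|\le1$, the vector $\partial_ix$
lifts to a tangent vector $\xi_i$ to $\up U$ at $x$ with
$\|\,|\xi_i|_{\log}\|\le1$. Extend $\xi_i$ by Lemma~\ref{L:flow}\,(i),
divide by a lift of $\lambda$, and let $P$ grow. By saturation we
obtain internal vector fields $v_i$ on $\up\C^N$ such that $v_i(x)$
lifts $\partial_ix/\lambda$ and
$$\|\Lip v_i\|\le1/\rho,\qquad|df(v_i)|\le c_f|f|,\quad
\|c_f\|\le1/\rho,$$
for all polynomials $f$ over $k$ and suitable $c_f\in\up\mathbb R$.

Let $\Phi_\tau$ be the time one flow of $\sum\tau_iv_i$. It preserves
$\up X$ and $o$. For $\|\tau\|<\rho$ it changes Euclidean distances and
each $|f|$ at most by the factor $2$. So it lies in $G$ and preserves
the fibres of $p$, hence the leaves.

The trajectories $y(t)=\Phi_{t\tau}z$ and $y'(t)=\Phi_{t\tau'}z$,
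$0\le t\le1$, stay at distance $<\rho$ from $x$. The derivative of
$y-y'$ differs from $\sum(\tau_i-\tau_i')v_i(x)$ by
$$\sum(\tau_i-\tau'_i)\bigl(v_i(y)-v_i(x)\bigr)+
\sum\tau'_i\bigl(v_i(y)-v_i(y')\bigr).$$
Gronwall's inequality gives $|y-y'|\le c|\tau-\tau'|$ with
$\|c\|\le1$. Hence the displayed expression is at most
$\eta|\tau-\tau'|$ with $\|\eta\|<1$. This gives \eqref{E:contr} and
the second equality in \eqref{E:isom}. The first one follows from (a)
applied to the image of the segment $[\tau,\tau']$.
\end{proof}

Call a set $T\subset\up\C^N$ \emph{$(d,r)$-thin} if for some $0<s<r$ it
is covered by an internal family of $m\in\up\mathbb N$ sets of diameter
$\le s$, where
$$\|m\|<(r/s)^{2d-1}.$$
By (a), for $T\subset M$ we may equally well measure these diameters by
$\delta$. So \emph{$0$-isometries preserve thinness}. By comparison of
volumes, the ball $\{\|\tau\|<r\}$ in $\up\C^d$ is not $(d,r)$-thin.

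\begin{lemma}\label{L:thin}
Let $T\subset\{\|x\|<1\}$ have diameter $\le r$, where $r>0$. If $T$
lies within distance $s<r$ of $\up W$ for an algebraic set $W$ of
dimension $<d$, then $T$ is $(d,r)$-thin. If $T$ is a $\Pi$-set which
is not $(d,r)$-thin, then $T$ contains a point with $\rho_d\ge r$.
\end{lemma}
\begin{proof}
The part of $W$ in a Euclidean ball of radius $R$ is covered by
$C(R/S)^{2d-2}$ balls of radius $S\le R$ (see \cite[Ch.~5]{YC}). Take
$S=s_1^j$ and $R=r_1^j$ with $s<s_1<r<r_1$ and $r_1$ close to $r$, and
double the small balls. This proves the first assertion. If $\rho_d<r$
on $T$, then $T$ is covered by the Euclidean $s^j$-neighbourhoods of
the sets $\up W$, where $s<r$ is rational and $W$ is a $k$-variety of
dimension $<d$. These are countably many internal sets. By saturation
finitely many of them cover $T$, so $T$ is thin.
\end{proof}

\begin{proof}[Proof of the Proposition]
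For $x\in Z$ and $0\le r\le1/2$ let $Z(x,r)$ be the set of points
joined to $x$ by a path in $Z$ of diameter $\le r$. For fixed $r$ these
$\Pi$-sets partition $Z$, and $Z(x,1/2)=Z$. By (a), the diameter of a
path is the same for $\delta$ and for $\|\cdot\|$. Hence for any
$x,y\in Z$ an element $g\in G$ with $gx\approx y$ maps $Z(x,r)$ onto
$Z(y,r)$. Put
$$\rho_d^*=\rho_d^*(Z)=\max_Z\rho_d;$$
the maximum exists by semicontinuity. Call $y\in Z$ \emph{$r$-generic}
if $\rho_d(y)\ge\min(r,\rho_d^*)$ for all $d$. Let $A(x,r)\subset\cL$
be the image of the set of $r$-generic points of $Z(x,r)$.

\smallskip
1) \emph{For $r>0$ the following are equivalent: $r\le\rho_d^*$; the
set $Z(x,r)$ is not $(d,r)$-thin; it contains a point with
$\rho_d\ge r$.} If $\rho_d(y)\ge r$ for some $y\in Z$, then $Z(y,r)$
contains all $\Phi_\tau y$ with $\|\tau\|<r$. By \eqref{E:isom} it is
not thin, and so neither is $Z(x,r)$. The second condition implies the
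third by Lemma~\ref{L:thin}, and the third trivially implies the first.
In particular, the numbers $\rho_d^*(Z)$ are preserved by
$0$-isometries from $X$ to $X'$.

\smallskip
2) \emph{The set $A(x,r)$ is nonempty and totally disconnected.} Run
through the distinct positive values $t$ of $\min(r,\rho_d^*)$ in
decreasing order, each time taking the largest $d$ with this value.
Starting from $x$, use 1) to replace the current point $y$ by a point
of $Z(y,t)$ with $\rho_d\ge t$. By \eqref{E:lip} the inequalities
obtained earlier are kept. We end at an $r$-generic point.

If $y\in Z(x,r)$ is $r$-generic, then $\rho_d(y)=\rho_d^*$ when
$\rho_d^*<r$, and $\rho_d(y)=\max(\rho_d(x),r)$ otherwise. So all such
$y$ have the same radii. By Lemma~\ref{L:radii}\,(iii), each function
$|f|$ takes only countably many values on $A(x,r)$. Hence it is
constant on every connected subset.

\smallskip
3) Suppose that for some $r$ all the sets $A(x,r)$ are single points.
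By Lemma~\ref{L:fibre}, $A(x,r)$ depends only on $p(x)$, so we get a
map $h_r\colon p(Z)\to p(Z)$. The set of triples $(p(x),r,p(y))$ with
$y$ an $r$-generic point of $Z(x,r)$ is closed, by saturation and
semicontinuity. Therefore $h_r$ is continuous. If it is defined for all
$r\in[0,1/2]$, then for the same reason it is a homotopy from
$h_0=\mathrm{id}$ to the constant map $h_{1/2}$.

It remains to show that $h_r$ is always defined. By induction, let
$a=\rho_{d+1}^*<b=\rho_d^*$, and suppose that $h_a$ is defined. We
treat $a<r<b$ in steps 4) and 5), and $r=b$ in step 6).

\smallskip
4) Choose $x^*\in Z$ with $\rho_d(x^*)=b$, and take $F_d$, $\pr$ and
$\Phi_\tau$ for this point. We claim that
\begin{equation}\label{E:cover}
Z(x^*,r)=\bigcup_{\|\tau\|\le r}Z(\Phi_\tau x^*,a).
\end{equation}
The inclusion $\supset$ is clear. Let $\gamma$ be a path in $Z$ of
diameter $\le r$ from $x^*$ to $y$. By \eqref{E:contr} and the
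contraction principle, for each $z$ on $\gamma$ there is a unique
$\tau(z)$ with $\|\tau(z)\|\le r$ and $\pr\Phi_{\tau(z)}z=\pr x^*$. It
depends on $z$ internally and continuously. The points
$\Phi_{\tau(z)}z$ form a path $\gamma'$ in $Z(x^*,r)$ starting at
$x^*$.

A point $w$ of $\gamma'$ has the same first $d$ coordinates as $x^*$,
and $\|w-x^*\|<\rho_d(x^*)$. So these $d$ coordinates begin an ordering
adapted to $w$. By Lemma~\ref{L:radii}\,(i), all coordinates of $w$ are
at distance $\le\rho_{d+1}(w)\le a$ from $F_d$. This applies to $x^*$
too. Hence $\|w-x^*\|$ is either $\le a$ or belongs to the countable
set $\|F_d\|$. But along $\gamma'$ these numbers fill an interval
containing $0$. So $\gamma'$ has diameter $\le a$. Applying
$\Phi_{-\tau(y)}$ to $\gamma'$, we get $y\in Z(\Phi_{-\tau(y)}x^*,a)$.

\smallskip
5) Now let $x\in Z$ be arbitrary. Choose $g\in G$ with $gx^*\approx x$
and put $\psi(\tau)=g\Phi_\tau x^*$. Then
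$\delta(\psi(\tau),\psi(\tau'))=\|\tau-\tau'\|$. Let $y_0,y_1$ be
$r$-generic points of $Z(x,r)$. By \eqref{E:cover},
$y_i\in Z(\psi(\tau_i),a)$ for some $\tau_0,\tau_1\in\up\C^d$ of norm
$\le r$. Thus
$$\rho_d(\psi(\tau_i))\ge r,\qquad p(y_i)=h_a(p(\psi(\tau_i))).$$
Take a Euclidean ball $\Omega=\{|\tau|\le R\}$, $\|R\|=r$, containing
$\tau_0$ and $\tau_1$. We shall join these two points in $\Omega$ by a
path on which $\rho_d\circ\psi\ge r$.

For a $k$-variety $W$ of dimension $<d$ and a rational $0<t<r$, let
$\Theta$ be the internal set of those $\tau\in\Omega$ for which
$\psi(\tau)$ is within Euclidean distance $t^j$ of $\up W$. Its points
are at distance $\ge r$ from $\tau_0$ and $\tau_1$. By
Lemma~\ref{L:thin} the set $\psi(\Theta)$ is $(d,r)$-thin, and hence so
is $\Theta$. Cover $\Theta$ by $m$ subsets of diameter $\le s$ as in
the definition of thinness. Consider the points $\zeta\in\Omega$ such
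that one of the segments $[\tau_0,\zeta]$, $[\tau_1,\zeta]$ meets
$\Theta$. They lie in $2m$ narrow cones. Since $\Omega$ has real
dimension $2d$, the proportion of its volume occupied by these cones
has norm at most $\|m\|(s/r)^{2d-1}<1$. So it is infinitesimal. We can
therefore avoid any finite number of the sets $\Theta$, and by
saturation all of them.

The image under $\psi$ of the resulting broken line is a path in
$Z(x,r)$ on which $\rho_d\ge r$. For $z$ on this path, the $a$-generic
points of $Z(z,a)$ are $r$-generic by \eqref{E:lip}. So $h_a\circ p$
maps the path to a connected subset of $A(x,r)$ containing $p(y_0)$ and
$p(y_1)$. By 2), $p(y_0)=p(y_1)$.

\smallskip
6) For $a<t<b$ the map $h_t$ is now defined. It retracts the continuum
$p(Z(x,b))$ onto the image $A_t$ of the set of $t$-generic points of
$Z(x,b)$. So the $A_t$ form a decreasing family of continua. Their
intersection $A(x,b)$ is connected, and by 2) it is a point.
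\end{proof}

\section{Proof of Theorem~\ref{T:main}}\label{S:proof}
For $s>0$ put
$$\Sigma_s=\{Z\in\Sigma:\rho_n^*(Z)\ge s\}=q(\{\rho_n\ge s\}).$$
This is a compact space. By Lemma~\ref{L:Sigma} and step 1) above, a
$0$-isometry induces a homeomorphism $\Sigma_s\to\Sigma'_s$. We shall
compare $\Sigma_s$, for small $s$, with the dual complex.

\begin{lemma}\label{L:dim}
$\dim\Sigma_s\le n$.
\end{lemma}
\begin{proof}
For $x,y\in M$ let $\Delta(x,y)$ be the infimum of those $\eps$ for
which some $\eps$-isometry $g$ of $X$ satisfies
$|\delta(gz,y)-\delta(z,x)|\le\eps$ for all $z$ in its domain. This is
a pseudometric. By saturation the infimum is attained and the closed
balls are $\Pi$-sets. So $\Delta$ is a metric on the set $\mathcal O$
of orbits meeting $\{\rho_n\ge s\}$.

The support of a point with $\rho_n\ge s$ is a component $W$ of $X$.
Apply Lemma~\ref{L:flow} to $W$ and to a set $P$ containing equations
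of $X$. The points of $\cL$ with support $W$ and $\rho_n\ge s$ form a
compact set, so the $\|\theta_i\|$ are bounded away from $0$ on it. By
\eqref{E:chart} and Lemma~\ref{L:flow}\,(ii), two points of
$M\cap\up U$ over this set which lie in one polydisc satisfy
$$\Delta(x,y)\le C\sum_i\bigl|\log\|\theta_i(x)\|-
\log\|\theta_i(y)\|\bigr|,$$
and in each polydisc at most $n$ indices $i$ contribute. Hence
$\mathcal O$ is covered by $C\eps^{-n}$ closed balls of radius $\eps$,
for every $0<\eps<1$. So its Hausdorff dimension, and with it its
topological dimension, is at most $n$.

The map $\Sigma_s\to\mathcal O$ is continuous. Indeed, given a point of
$\mathcal O$, remove those balls of the cover which do not contain it.
What remains has open preimage and lies within $2\eps$ of the point.
The fibres of the map are spaces of connected components of compact
sets, so they have dimension $0$. It remains to apply Hurewicz's
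theorem on maps which lower dimension \cite[Ch.~VI]{HW}.
\end{proof}

Choose linear coordinates over $k$ so that the projections
$\pr_I\colon X\to\C^n$, $x\mapsto x_I$, to all sets $I$ of $n$
coordinates are finite. For each $I$ choose a $k$-hypersurface
$H_I=\{f_I=0\}\subset\C^n$ containing the origin and the images of all
points where $X$ is singular or some $\pr_J$ is ramified. Put
$$\sigma(x)=\max_I\dist(x_I,H_I(K)),\qquad x\in M.$$
By \eqref{E:dist}, $\sigma$ is an upper semicontinuous function on
$\cL$. So $\cL_s=\{\sigma\ge s\}$ is compact.

\begin{lemma}\label{L:sigma}
The map $q$ sends $\cL_s$ onto $\Sigma_s$ with contractible fibres.
\end{lemma}
\begin{proof}
We first show that for $x$ in a leaf $Z$
\begin{equation}\label{E:sigma}
\rho_n(x)\le\sigma(x)\le\rho_n^*(Z).
\end{equation}
The left inequality follows from Lemma~\ref{L:radii}\,(iv). Let
$0<r<r_1<r_2<\dist(x_I,H_I(K))$. Over the Euclidean ball of radius
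$r_2^j$ around $x_I$, the projection $\pr_I$ has a holomorphic section
through $x$. The Jacobians $u_J$ of $\pr_J$ with respect to $\pr_I$ are
invertible regular functions on $X\setminus\{f_I=0\}$. Since $\|f_I\|$
is bounded away from $0$ on the ball, we have
$\bigl|\log|u_J|\bigr|\le Cj$ on this section. By the gradient estimate
for harmonic functions, $\log|u_J|$ varies only infinitesimally over
the ball of radius $r_1^j$.

Choose $J$ with $|u_J(x)|$ maximal. By Cramer's rule, the inverse of
$d\pr_J$ is bounded by $C$ on the sheet over the smaller ball. Lifting
segments, we get a section $\chi$ of $\pr_J$ through $x$, with
derivative bounded by $C$, over the Euclidean ball of radius $r_1^j/C$
around $x_J$. If $\|w-x_J\|\le r$, then $x_J$ can be moved to $w$ by a
$2$-bi-Lipschitz diffeomorphism with compact support in this ball.
Transfer it by $\chi$ and extend it by the identity. The result changes
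lengths in $\up X$ by a bounded factor, so it lies in $G$. Hence all
these points $\chi(w)$ lie in the orbit of $x$, and therefore in $Z$.
By Lemma~\ref{L:thin}, applied in $\C^n$, one of the $w$ has
$\rho_n(w)\ge r$. Then $\rho_n(\chi(w))\ge r$, which proves
\eqref{E:sigma}.

By \eqref{E:sigma}, $q(\cL_s)=\Sigma_s$. For $Z\in\Sigma_s$ the
contraction $h_r$ of $p(Z)$ preserves $p(Z)\cap\cL_s$. Indeed, for
$r<s$ it moves points by a distance $<s$, and this keeps the inequality
$\sigma\ge s$. For $r\ge s$ we have $\sigma\ge\rho_n\ge s$ on its
image.
\end{proof}

\begin{lemma}\label{L:poly}
The space $\cL_s$ is an ANR. For small $s$ it maps with contractible
fibres onto a compact polyhedron which has the simple homotopy type of
the dual complex of $(X,o)$.
\end{lemma}
\begin{proof}
Let $\fb\subset k[X]$ be the ideal generated by all $f_I$. Its zero set
$B$ is nowhere dense and contains $o$ and the singular locus. As usual,
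the seminorm of an ideal is the maximum over its generators. Let
$e=\max\deg f_I$. All derivatives of $f_I$ have seminorm $\le1$, and
one of them is a nonzero constant. So by \eqref{E:dist} the distance to
$H_I$ lies between $|f_I|$ and $|f_I|^{1/e}$, and
$|\fb|\le\sigma\le|\fb|^{1/e}$.

Put $\mathfrak a_{I,\kappa}=(f_I^{(\kappa)})+\fb^e$ for
$0\le|\kappa|\le e$. Where $|\fb|>0$, the function $\sigma$ does not
change if in \eqref{E:dist} we replace every $|f_I^{(\kappa)}|$ by
$|\mathfrak a_{I,\kappa}|$. Indeed, if $|f_I|\ge|\fb|^e$, then the only
terms affected are $\ge1$ before and after the change. If
$|f_I|<|\fb|^e$, then the $I$-th minimum is $\le|\fb|$ before and after
it, while an index with $|f_I|=|\fb|$ contributes at least $|\fb|$.

The zero sets of $\fm$, $\fb$ and all $\mathfrak a_{I,\kappa}$ lie in
$B$. Take a resolution $\pi\colon Y\to X$ over $k$ which is an
isomorphism outside $B$, makes these ideals invertible, and for which
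$D=\pi^{-1}(B)$ is an snc divisor. The functions $|\fm|$ and $\sigma$
factor through the retraction of Theorem~\ref{T:Thu}. Hence $\cL_s$
retracts onto the subset
$$\Gamma_s=\{|\fm|=1/2,\ \sigma\ge s\}$$
of the cone over $\Gamma(D)$, and the homotopy contracts each fibre in
itself. On this cone the function $u=-\log|\fm|$ is nonnegative and
linear on the faces, and among the edges it is positive exactly on
those corresponding to components of $E=\pi^{-1}(o)$. The function
$w=-\log\sigma$ is homogeneous, piecewise linear and positive outside
the vertex. So $\{w=1\}$ is isomorphic to a subdivision of $\Gamma(D)$,
and radial projection identifies $\Gamma_s$ with the compact polyhedron
$$\{w=1,\ u\ge\log2/\log(1/s)\}.$$
For small $s$ this is the complement in $\Gamma(D)$ of an open regular
neighbourhood of the subcomplex spanned by the components not in $E$.
Such a complement is PL homeomorphic to a regular neighbourhood of
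$\Gamma(E)$, and so it has the simple homotopy type of $\Gamma(E)$.

Finally, fix any $s$. We may also make $\pi$ resolve the ideals
$(f)+\fb^m$ for any $m$ and any finite set of functions $f$. Then these
$|f|$ vary by at most $2^{-m}$ on the fibres of the retraction. So
$\cL_s$ deforms onto compact polyhedra by arbitrarily small homotopies,
and it is an ANR by Hanner's criterion \cite{Hanner}.
\end{proof}

Now take $s$ small enough for both $X$ and $X'$.
Lemmas~\ref{L:sigma} and~\ref{L:poly} give surjections with
contractible fibres
$$\Gamma_s\longleftarrow\cL_s\longrightarrow\Sigma_s\cong\Sigma'_s
\longleftarrow\cL'_s\longrightarrow\Gamma'_s.$$
Their sources are compact ANRs, and by Lemma~\ref{L:dim} all their
targets have finite dimension. By Theorem~\ref{T:CE},
$\Gamma_s\times Q$ is homeomorphic to $\Gamma'_s\times Q$, so
$\Gamma_s$ and $\Gamma'_s$ have the same simple homotopy type. By
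Lemma~\ref{L:poly}, so do $\Gamma(E)$ and $\Gamma(E')$. \qed

\section{A tetrahedral singularity}
We now show by an example that all exponents $\alpha<1$ are needed in
Theorem~\ref{T:main}. In particular, the dual complex is not a
topological invariant; for the weight filtration this phenomenon goes
back to \cite{SS}.

\begin{theorem}\label{T:sharp}
For every $\alpha<1$ there are two isolated $3$-dimensional
singularities which are bi-$\alpha$-H\"older homeomorphic for the inner
distances and whose dual complexes are homotopy equivalent to the
sphere $S^2$ and to a point.
\end{theorem}
\begin{proof}
We start with the hypersurfaces
$$X=\{xyzw+x^5+y^5+z^5+w^5=0\},\qquad X'=\{xy+z^{26}+w^{26}=0\}$$
in $\C^4$. The blowup of $X$ at the origin has four exceptional planes,
which form a tetrahedron. Near them its only singularities are $30$
nodes, five on each edge. Blowing up the planes one after another, we
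get a small resolution of the nodes and a log-resolution of $(X,o)$.
The complex $\Gamma(E)$ is the boundary of a $3$-simplex.

The $E_i$ are planes blown up at $30$ points in all. Each of the six
double curves $E_i\cap E_{i'}$ is met transversally, once, by an
exceptional curve which meets no other double curve. So the map
$$\mathbb Z^{34}=\bigoplus H^2(E_i)\to
\bigoplus H^2(E_i\cap E_{i'})=\mathbb Z^6$$
is onto. The Mayer--Vietoris spectral sequence gives
$H^2(E)=\mathbb Z^{29}$, $H^3(E)=0$ and $H^4(E)=\mathbb Z^4$, whence
$H_2(E)=\mathbb Z^{29}$. The link $L$ of $(X,o)$ is simply connected
\cite{Milnor}. The cohomology sequence of a neighbourhood of $E$ and
its boundary $L$ becomes, by duality,
$$0\to H_2(L)\to H_2(E)\to H^4(E)\to0.$$
Thus $H_2(L)=\mathbb Z^{25}$.

The singularity $X'$ is an isolated compound Du Val point. So it is
terminal, and its dual complex is contractible by
\cite[Theorem 2]{dFKX}. It has a small resolution whose exceptional set
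is a chain of $25$ rational curves, and the same sequence gives
$H_2(L')=\mathbb Z^{25}$. Both links are simply connected and stably
parallelizable, so by Smale's classification \cite{Smale} they are
diffeomorphic. Being compact, they are Nash diffeomorphic. The distance
to the origin is a Nash trivial fibration on each punctured germ
\cite{CS}. We obtain a semialgebraic homeomorphism
$\varphi\colon(X,o)\to(X',o)$ which preserves this distance and is a
diffeomorphism outside $o$. For some $c>0$ the differentials of
$\varphi$ and $\varphi^{-1}$ at a point $v$ are bounded by
$C|v|^{-c}$.

Let $\iota$ be the map on $\C^4$ given by all monomials of degrees $m$
and $m+1$, where $m>c$. It is finite and injective, and it is an
embedding outside $o$. So $\iota(X)$ and $\iota(X')$ are (nonnormal)
isolated singularities with the same log-resolutions as $X$ and $X'$.
Near $o$, up to bounded factors, $|\iota(v)|=|v|^m$ and $d\iota$
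multiplies lengths by $|v|^{m-1}$. Hence
$\varphi_m=\iota\varphi\iota^{-1}$ satisfies
$$|\varphi_m(u)|\le C|u|,\qquad|d\varphi_m(u)|\le C|u|^{-c/m}.$$
Let $t=\ell(u,u')$. If $t\ge|u|/2$, then, going through the origin, we
get $\ell(\varphi_mu,\varphi_mu')\le Ct$. Otherwise a shortest path
from $u$ to $u'$ stays at distance $\ge t$ from the origin, and
$\ell(\varphi_mu,\varphi_mu')\le Ct^{1-c/m}$. The same holds for
$\varphi_m^{-1}$. It remains to take $m$ large.
\end{proof}

\section{Some remarks}
Every finite connected complex occurs as the dual complex of an
isolated singularity \cite{Kollar}. So the invariant of
Theorem~\ref{T:main} takes all possible values. For example,
singularities whose dual complexes are the lens spaces $L(7,1)$ and
$L(7,2)$ are never bi-Lipschitz homeomorphic, although these spaces are
homotopy equivalent.

The proof also gives an obstruction to being metrically conical.
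Suppose that $(X,o)$ is inner bi-Lipschitz homeomorphic to the metric
cone over a closed connected Riemannian manifold. Dilations by factors
of norm $1$ and diffeomorphisms of this manifold with bounded
distortion act transitively on the path connected set $M$. So $\Sigma$
is a point, and $\Gamma(E)$ is contractible. In particular, the
tetrahedral singularity above is not metrically conical.

The link of an isolated singularity carries a contact structure, and
McLean \cite{McLean} showed that it retains information about
discrepancies. By the proof of Theorem~\ref{T:sharp}, the link as a
smooth manifold does not determine the homotopy type of $\Gamma(E)$.
Does the link as a contact manifold determine it?

\end{document}
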